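\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\tX}{\widetilde X}
\newcommand{\A}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{On quasi-isometries of the fundamental group\\ of a random clique complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Once the triangles of $G_{n,p}$ span its cycle space, and for some time afterwards, the fundamental group $\Gamma$ of its clique complex is an infinite hyperbolic group with property (T). We show that for $\log^6n\le np^2\le \exp(\log^{1/2-\eps}n)$ this group is, with high probability, quasi-isometrically rigid in the strongest sense: every quasi-isometry of $\Gamma$ is at bounded distance from a left translation. Moreover, two independent samples are not quasi-isometric. The same holds for Linial--Meshulam complexes.
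\end{abstract}

\section{Introduction}

Our aim is to show that, over a range of densities starting just above the point where the triangles of $G_{n,p}$ span its cycle space, the fundamental group of the clique complex has only the obvious large-scale symmetries (Theorem~\ref{main}). Here is the context.

Write $X(G)$ for the complex obtained by filling in the triangles of a graph $G$. It is the 2-skeleton of the clique complex, so it has the same fundamental group. The triangles span the cycle space exactly when $H_1(X(G);\mathbb Z/2)=0$. DeMarco, Hamm and Kahn \cite{DHK} proved that this holds for $G=G_{n,p}$ with high probability (w.h.p.) once $np^2\ge(3/2+\eps)\log n$; see \cite{Kahle,Mehta} for other coefficients. The group $\pi_1(X(G))$ survives much longer, until $p=n^{-1/3+o(1)}$. In between it is hyperbolic \cite{Babson,CFH} and has property (T) \cite{Zuk,HKP}. So the theorem of \cite{DHK} opens a phase in which $G$ defines a large random group that first homology does not see, and one would like to know how much this group remembers.

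A map $\phi$ of metric spaces is a \emph{quasi-isometry} if, for some $K$, its image is $K$-dense and $d(x,y)/K-K\le d(\phi x,\phi y)\le Kd(x,y)+K$ for all $x,y$. Groups carry word metrics. The following has long been asked of random groups; see \cite{Ollivier} and \cite[Chapter 25]{DK}.

\begin{question}\label{Q}
Is a random group quasi-isometrically rigid? Can two independent random groups be quasi-isometric?
\end{question}

\begin{thm}\label{main}
Fix $\eps>0$, let $D=np^2$, and suppose
\begin{equation}\label{range}
\log^6n\le D\le\exp(\log^{1/2-\eps}n).
\end{equation}
Let $\Gamma,\Gamma'$ be independent copies of $\pi_1(X(G_{n,p}))$. Then w.h.p.

{\rm(a)} every quasi-isometry $\Gamma\to\Gamma$ is at bounded distance from a unique left translation, the bound depending only on $\Gamma$ and $K$;

{\rm(b)} $\Gamma$ and $\Gamma'$ are not quasi-isometric.

\noindent
The same is true, with $D=np$, for the fundamental group of the Linial--Meshulam complex \cite{LM}, which has all edges on $n$ vertices and contains each triangle independently with probability $p$.
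\end{thm}

\begin{cor}\label{cor}
W.h.p.\ every finitely generated group quasi-isometric to $\Gamma$ maps, with finite kernel, onto a finite index subgroup of $\Gamma$.
\end{cor}

What we prove is a deterministic statement. Given $n$ and $D$ satisfying \eqref{range}, put
\[
g=2\lceil\sqrt{\log n}\,\rceil,\qquad r=\lceil\sqrt g\,\rceil,\qquad \theta=e^{-g/100},\qquad \eta=10\log^{-5/2}n .
\]
The \emph{degree} of an edge is the number of triangles containing it. Two edges are \emph{adjacent} if they lie in a common triangle, and the \emph{profile} of an edge is the multiset of degrees of the edges adjacent to it. The \emph{incidence graph} of a complex joins each triangle to its three edges. Call a connected simplicial 2-complex $X$ on $n$ vertices, with universal cover $\tX$, \emph{typical} if

\smallskip
(T1) every edge has degree $(1\pm\eta)D$;

(T2) every vertex link is connected, and the nontrivial eigenvalues of its simple random walk have modulus at most $0.1$;

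(T3) in the incidence graph of $\tX$, every connected subgraph with at most $g\log g$ incidences has cycle rank at most $18$.

\begin{thm}\label{det}
Let $n$ be large in terms of $\eps$, and let $X,X'$ be typical.

{\rm(a)} If the edges of $X$ have distinct profiles, then every quasi-isometry of $\tX$ is at bounded distance from a unique deck transformation, the bound depending only on $X$ and $K$.

{\rm(b)} If $\tX$ and $\tX'$ are quasi-isometric, then some edge of $X$ has the same profile as some edge of $X'$.
\end{thm}

We have found no answer in the literature to either part of Question~\ref{Q} for the usual models of random groups. Estimates of conformal dimension \cite{Mackay1,Mackay2,DM,Frost} show that random groups pass through infinitely many quasi-isometry classes as the parameters grow, but they do not separate two samples with the same parameters. Isomorphism rigidity is known for a fixed number of random relators \cite{IK}. Rigidity of quasi-isometries is known for some highly structured hyperbolic spaces, such as quaternionic hyperbolic spaces \cite{Pansu} and Fuchsian buildings \cite{BP,Xie}, and for specially built examples \cite{KK}.

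The difficulty is that $K$ may be enormous compared with $n$, so a quasi-isometry need not respect any local structure. We consider functions on $\tX$ with finite $\ell^q$ energy, for $q$ barely above the least exponent at which interesting ones exist. A quasi-isometry can a priori change the energy by a factor depending on $K$. But for this $q$ the energy turns out to be determined, up to a factor $1+o(1)$, by a count of cohomology classes that quasi-isometries preserve exactly. The classes of single triangles are the cheapest ones, so triangles must go to triangles.

The use of $\ell^q$-cohomology near its critical exponent goes back to Pansu and Gromov; see \cite{Gromov,BP2}. Our test functions are of the branching kind used in \cite{BK,Mackay2}, and the invariant that recovers the energy is a form of total persistence \cite{CEHM}. The link between the two (Lemmas~\ref{L2} and~\ref{L3}) is the main new point.

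Section~\ref{Pre} derives Theorem~\ref{main} from Theorem~\ref{det} and sets up the geometry of $\tX$. Section~\ref{ML} states three lemmas, whose proofs occupy Sections~\ref{P1}--\ref{P3}. Theorem~\ref{det} and Corollary~\ref{cor} are proved in Section~\ref{PT}, and Section~\ref{Coda} discusses what remains open.

\medskip\noindent
\emph{Usage.} Asymptotic notation refers to $n\to\infty$ and is uniform in everything except $\eps$. In particular it never depends on a quasi-isometry. Note that $D^{O(\log\log n)}$ and $2^{O(r)}$ are both $e^{o(g)}$. The link of $x$ is $L_x$. Cochains are real, $\delta$ is the coboundary, and $1_e,1_t$ are the indicators of an oriented edge and triangle. We write $\TT=\mathbb R/\mathbb Z$, with its usual distance $d$.

\section{Preliminaries}\label{Pre}

Since $\pi_1(X)$ is equivariantly quasi-isometric to $\tX$, Theorem~\ref{main} follows from Theorem~\ref{det} and the next statement.

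\begin{prop}\label{random}
In either model of Theorem~\ref{main}, w.h.p.\ $X$ is typical, its edges have distinct profiles, and it shares no profile with an independent copy.
\end{prop}

\begin{proof}
Connectivity is standard, and (T1) follows from Chernoff's inequality. Given its vertex set, a link is a binomial random graph of average degree $(1+o(1))D$. It is connected with probability $1-o(1/n)$, and by \cite[Theorem 1.1]{HKP} its nontrivial eigenvalues are $O(D^{-1/2})$ with probability $1-o(1/n)$. This gives (T2).

For (T3), take $m\le g\log g$ triangles of $\tX$, connected through shared edges, and let their 1-skeleton $H$ have $k$ vertices and $l$ edges. Their incidence graph has cycle rank $2m-l+1$. We can build $H$ from one edge by steps of two kinds: join a new vertex to both ends of an edge, or add an \emph{extra} edge between old vertices. So $l\ge2k-3$, and it suffices to show $m\le k+7$.

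In $G_{n,p}$ the expected number of subgraphs with $i\le g\log g+2$ vertices and $2i+1$ edges is at most $\sum_i pi^2(i^4D)^i=n^{-1/2+o(1)}$. So w.h.p.\ every subgraph of this order has an orientation with outdegrees at most 2. Such orientations lift to covers, whence $l\le2k$ and there are at most three extra edges. Until the first is added, nonadjacent vertices have at most two common neighbors, and each extra edge raises this bound by at most one. Thus $m\le(k-2)+2+3+4$.

In the Linial--Meshulam model the expected number of sets of $i+1$ triangles on $i\le g\log g$ vertices is $n^{-1+o(1)}$. So w.h.p.\ every set of at most $g\log g$ triangles has distinct representatives among its vertices. These also lift, and $m\le k$.

For profiles, fix vertex pairs $e_1=xy$ and $e_2\not\ni x$. (For the comparison with an independent copy, condition on that copy and take $e_2=\emptyset$.) Let $Z$ be the set of $z\notin e_2$ with $xyz\in X$. In the clique model let $U$ be the set of vertices outside $e_1\cup e_2$ whose only neighbor in $e_1\cup e_2$ is $x$, and expose all pairs except those joining $Z$ to $U$. In the other model let $U$ be the complement of $e_1\cup e_2\cup Z$, and expose all triples except the $xzu$ with $z\in Z$, $u\in U$.

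The only entries of the two profiles still undetermined are the degrees of the $xz$, $z\in Z$. They are independent, of the form $b_z+{\rm Bin}(|U|,p)$. Outside an event of probability $o(n^{-4})$ we have $|Z|\ge D/2$, $|U|p=(1+o(1))D$, and $0\le b_z\le20$ for all $z$. Consider the pairs $\{2i,2i+1\}$ within $\sqrt D$ of $|U|p$. Except with probability $e^{-\Omega(\sqrt D)}$, each of them contains one of our degrees. Given the pair in which each degree lies, the parities are independent, and in these central pairs each parity has probability at most $2/3$. So the profiles agree with probability at most $o(n^{-4})+e^{-\Omega(\sqrt D)}=o(n^{-4})$.
\end{proof}

From now on $X$ is typical, and vertices, edges and triangles are those of $\tX$ unless we say otherwise.

\begin{prop}\label{link}
Let $U$ be a nonempty set of vertices of $L_x$, each with at most $40$ neighbors in $L_x$ outside $U$. Then the nontrivial eigenvalues of the walk on $L_x[U]$ have modulus at most $0.1+o(1)$. The graph $L_x[U]$ is connected, and stays so if we delete at most $2D$ edges, at most $0.9D$ at any vertex.
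\end{prop}

\begin{proof}
All degrees in $L_x$ and $L_x[U]$ are $(1+o(1))D$, so the first claim is interlacing for adjacency matrices. Hence a set $A$ with $|A|\le|U|/2$ sends at least $0.4D|A|$ edges to $U\setminus A$. Only sets of size at most 5 could be cut off by the deletion, and the remaining degrees are too large for that.
\end{proof}

For $q>1$ and $b,b'>0$, put $\beta=q-1$ and
\[
m(b,b')=\min_{0\le\alpha\le1}\big[b\alpha^q+b'(1-\alpha)^q\big]=\big(b^{-1/\beta}+b'^{-1/\beta}\big)^{-\beta}.
\]
This decreases with $q$. The minimum is attained at $\alpha=b^{-1/\beta}/(b^{-1/\beta}+b'^{-1/\beta})$, which is $\frac12+o(1/q)$ when $b,b'=1+o(1)$ and $q\ge2$. A \emph{flag} is a pair $(t,e)$ with $e$ an edge of the triangle $t$.

\begin{prop}\label{weights}
There are $q=q(X)$, with $2^{q-1}=(1+o(1))D$, and numbers $c(t,e)=1+o(1)$ such that for every flag
\begin{equation}\label{eigen}
\sum_{s\supset e,\ s\ne t}m\big(c(s,e'),c(s,e'')\big)=(1-\theta)\,c(t,e),
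\end{equation}
where $e',e''$ are the other two edges of the triangle $s$.
\end{prop}

\begin{proof}
We solve this on $X$ and lift. For a function $f$ on flags, let $Pf(t,e)$ be the average of $f(s,e')$ over triangles $s\supset e$ and edges $e'\ne e$ of $s$. This Markov operator preserves the uniform measure and factors through the walk $Q$ on edges that moves to a random adjacent edge.

By (T2) and the trickling down theorem \cite{Opp}, the walk on the vertices of $X$, with edges weighted by their degrees, has second eigenvalue at most $0.1/(1-0.1)=1/9$. Let $h$ be a function on edges with stationary mean zero, and let $\bar h_x$ be its weighted mean over the edges at $x$. Then $\mathbb E\,\bar h_x^2\le\frac59\|h\|^2$, while (T2) gives $\langle Qh,h\rangle=\mathbb E\,\bar h_x^2\pm0.1\|h\|^2$. So $Q$ has norm at most $2/3$ on such $h$. It follows that $\sum_{i\ge0}P^i$ has norm $O(\log n)$ on functions of mean zero with the sup norm.

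Write $c=e^f$ and $2^\beta=De^{-\sigma}/(1-\theta)$. For small $f$ and $\sigma$, \eqref{eigen} reads
\[
f=Pf+\sigma+N(f,\sigma),
\]
with $N$ continuous and $\|N\|_\infty=O(\eta+\|f\|_\infty^2)$. Let $\bar N$ be the mean of $N$. The map $(f,\sigma)\mapsto(\sum_iP^i(N-\bar N),-\bar N)$ sends the box $\|f\|_\infty,|\sigma|\le\log^{-5/4}n$ into itself, and Brouwer's theorem gives a solution.
\end{proof}

The incidence graph is locally a tree, except at isolated places that we now mark.

\begin{prop}\label{cores}
There is a family of edge-disjoint subcomplexes, called \emph{cores}, each consisting of $O(g)$ triangles connected through shared edges, at most $36$ on any edge, with the following property. Call the remaining triangles \emph{free}, and define a \emph{gallery} of length $k$ to be a nonbacktracking walk $e_0,t_1,e_1,\dots,t_k,e_k$ in the incidence graph with all $t_i$ free. Then no gallery of length at most $20g$ repeats an edge or contains two core edges.
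\end{prop}

\begin{proof}
Let $\ell=40g+2$. Consider subgraphs of the incidence graph in which every component has minimum degree at least 2, some cycle rank $\rho\le18$, and at most $(2\rho-1)\ell$ incidences. By Zorn's lemma there is a maximal one, $\mathcal C$.

Suppose some nonbacktracking walk of length at most $\ell$, using no incidence of $\mathcal C$, repeats a node or visits $\mathcal C$ twice. Add a shortest such walk to $\mathcal C$. This creates a new cycle component, or raises the rank of a component by one, or merges two components. In each case the bound $(2\rho-1)\ell$ persists. The new component has at most $71\ell$ incidences, so its rank is at most 18 by (T3). This contradicts maximality.

So there is no such walk, and we may take as cores the subcomplexes formed by the triangles of the components of $\mathcal C$. (Every core edge is in $\mathcal C$ or one step from it.)
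\end{proof}

We will often use the following consequence.

\smallskip\noindent
$(*)$ \emph{Distinct galleries of length at most $10g$ from a given edge, including the trivial one, end at distinct edges, and at most one ends at a core edge.}

\begin{prop}\label{radial}
Fix a \emph{base} triangle $t_0$. There are nonnegative integers $|x|$, zero exactly for the vertices of $t_0$, and nonnegative integers $j_x(y)$, $y\in L_x$, changing by at most $1$ along edges of $L_x$, such that

{\rm(a)} $|y|-|x|$ is $-1$, $0$ or $1$ according as $j_x(y)$ is $0$, $1$ or at least $2$;

{\rm(b)} only $O(gD)$ vertices $y$ of $L_x$ have $j_x(y)\le1$;

{\rm(c)} if $1\le j_x(y)\le3g$, then $j_x(z)=j_x(y)+1$ for all but at most one of the free triangles $xyz$.
\end{prop}

\begin{proof}
Call cores and free triangles \emph{blocks}. Two blocks share at most one edge. For a block $b$, glue disjoint copies of its triangles along their common edges, and let $H_b$ be the 1-skeleton of the result, a connected simple graph mapping to $\tX$. Form a simply connected complex $Y$ from the 1-skeleton of $\tX$ by subdividing every edge once and attaching a cone over each $H_b$. Make each 2-cell a Euclidean triangle with angles $\pi/6,\pi/2,\pi/3$ at the old vertex, the midpoint and the apex.

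Links of midpoints and apexes have girth at least 4 and 6. Links of old vertices have girth more than $40g$, because a cycle of length $2k$ in one yields a gallery of length at most $k$ that is closed or joins two core edges. So $Y$ is CAT(0) \cite[II.5]{BH}. Its edges are geodesics, so each $H_b$ embeds. If distinct blocks $b,b'$ share vertices $x,y$, the quadrilateral through $x$, $y$ and the two apexes has angles at least $2\pi/3$ at the apexes and at least $\pi/3$ at $x$ and $y$. Its angle sum is at most $2\pi$, so equality holds, and $xy$ is an edge of both blocks.

Now replace each block by the full simplex on its vertices, getting a simply connected complex $X^+\supset\tX$. The link $L_x^+$ is the union of the simplices $b\setminus x$ over blocks $b\ni x$. Let $\Lambda$ be the incidence graph between these simplices and their vertices. By the previous paragraph, $\Lambda$ is the link of $x$ in $Y$ with some leaves added, so its girth exceeds $40g$. Hence $L^+_x$ is flag and has no induced 4- or 5-cycles; that is, $X^+$ is systolic.

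Let $|x|$ be the graph distance from $x$ to $t_0$ in $X^+$. The projection lemma of Januszkiewicz and \'Swi\k atkowski \cite[Section 7]{JS} says that if all vertices of a simplex $\sigma$ are at distance $k>0$, then the vertices at distance $k-1$ in the link of $\sigma$ form a nonempty simplex. For $|x|>0$, let $R_x$ be this simplex for $\sigma=x$, and let $j_x$ be the distance from $R_x$ in $L_x^+$. For $|x|=0$, let $R_x=t_0\setminus x$ and let $j_x$ be one more than that distance. The projection lemma for edges gives (a), and (b) holds because $|R_x|=O(g)$.

For (c), root $\Lambda$ at $R_x$ if this is a vertex, and otherwise at the simplex containing it. The ball of radius $10g$ about the root is a tree. If the free triangle $xyz$ is not on the way from $y$ to the root, then within this tree $z$ is reached only through $y$.
\end{proof}

For an edge $e=xy$ with $|x|\le|y|$, put $j(e)=j_x(y)$, and call $e$ \emph{horizontal} if $j(e)=1$. Every triangle has a horizontal edge. The \emph{level} of $e$ is $(|x|,j(e))$, ordered lexicographically, and the level of a triangle is the least level of its edges.

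Suppose $j(e)\le2g$. A free triangle $xyz$ is \emph{outward} for $e$ if $j_x(z)=j(e)+1$. (For horizontal $e$ this is symmetric in $x$ and $y$.) All but at most 37 triangles on $e$ are outward, and all but at most one if $e$ is not a core edge. When $j(e)<2g$, the edges $xz,yz$ of an outward triangle are \emph{children} of $e$. We have $j(xz)=j(e)+1$, while $j(yz)$ is 2 if $e$ is horizontal and 1 otherwise.

Children have higher level than $e$, and $xyz$ is not outward for either of them. So by (c) an edge has at most one parent, and the edges with $j\le2g$ form a forest. The edges of $t_0$ are among its roots, and its descending lines are galleries. For $e$ in the forest put $c(e)=c(t,e)$, where $t$ is the free triangle on $e$ that is not outward, or any triangle on $e$ if there is none.

\medskip
Let $H^2_c$ be the space of finitely supported 2-cochains modulo coboundaries of finitely supported 1-cochains, and write $[t]$ for the class of $1_t$. It pairs with \emph{cycles}, meaning possibly infinite 2-chains with zero boundary. We build cycles by pushing loops to infinity.

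Call a set $F$ of triangles \emph{thin} if $|F|\le2D$ and at most $0.9D$ of them share an edge. Suppose $z,z'\in L_x$ have $2\le j_x\le g+2$. A \emph{detour} for the path $zxz'$ is a path in $L_x$ that climbs from $z$ through outward triangles to $U=\{j_x\ge g+2\}$, travels in $U$, and descends in the same manner to $z'$. By Proposition~\ref{link} there is a detour that uses no triangle of a given thin set.

To \emph{push} a loop whose vertices all have $|x|=k$, replace each of its edges by the other two edges of an outward triangle, and then take a detour at each of the old vertices. The new loop has $|x|=k+1$ throughout, and it differs from the old one by the boundary of a sum of triangles, each with a vertex at $|x|=k+1$. Repeating this forever extends a finite 2-chain bounded by the original loop to a cycle.

\begin{prop}\label{cycles}
{\rm(a)} If $h$ is a finitely supported 1-cochain and $\delta h$ has thin support, then $\delta h=0$. In particular $[t]\ne0$, and $[t]\ne\pm[t^*]$ for distinct triangles $t,t^*$.

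{\rm(b)} Let $t=xyz$ and $t^*=xyz^*$ be distinct outward triangles of $e=xy$, where $j(e)\le g+1$. Then there is a cycle $Z(t,t^*)$ equal to $t-t^*$ plus triangles of higher level than $e$.
\end{prop}

\begin{proof}
(a) If $t_0$ is in the support, take it as base and push its boundary, avoiding the support. The resulting cycle pairs nontrivially with $\delta h$, which is impossible.

(b) Say $|x|\le|y|$. In the loop $xzyz^*$ take a detour at $x$, and also at $y$ if $e$ is horizontal. Then push.
\end{proof}

\section{Main lemmas}\label{ML}

A 1-cochain $W$ is \emph{almost closed} if $\delta W$ has finite support, and it then \emph{represents} the class of $\delta W$. Let $\A\subseteq H^2_c$ be the space of classes so represented. Since $\tX$ is simply connected, two representatives of a class differ by $\delta\chi$, for some function $\chi$, off a finite set.

Let $\phi:\tX\to\tX'$ be a quasi-isometry. We let it send vertices to vertices and edges to paths of bounded length, so that it pulls back 1-cochains. A loop of bounded length bounds a 2-chain of bounded size nearby, so an almost closed cochain vanishes on all but finitely many such loops. It follows that $\phi$ induces a map $\phi^*:\A'\to\A$, and that maps at bounded distance from each other induce the same map. Thus $\phi^*$ is an isomorphism, with inverse $\psi^*$ for any quasi-inverse $\psi$.

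Fix an exponent $q$ with $2^{q-1}=(1+o(1))D$. For a function $v$ from the vertices to $\TT$, put
\[
a(xy)=d(v(x),v(y)),\qquad \EE=\EE(v)=\sum_ea(e)^q .
\]
We call $\EE$ the \emph{energy}. Let $I_{xy}$ be a shortest closed arc joining $v(x)$ and $v(y)$.

For an open arc $K\subset\TT$, let $\A_v(K)$ be the space of classes having a representative on whose support the values of $v$ lie in a compact subset of $K$. For $\xi\in\TT$ and $0<\lambda\le1/2$, put
\[
K_0=(\xi-\lambda/4,\ \xi),\qquad K_1=(\xi+\lambda,\ \xi+5\lambda/4),
\]
\[
N_v(\xi,\lambda)=\dim\big(\A_v(K_0)\cap\A_v(K_1)\big).
\]
This function is lower semicontinuous. The \emph{persistence} of $v$ is
\[
\Pi(v)=\int N_v\,d\mu,\qquad d\mu=q(q-1)\lambda^{q-2}\,d\xi\,d\lambda .
\]
The normalization is such that $\mu\{[\xi,\xi+\lambda]\subseteq I\}=|I|^q$ for an arc $I$ of length at most $1/2$.

Suppose $u$ has finite energy on $\tX'$, and $v=u\circ\phi$ off a finite set. Then $v$ has finite energy. Also, the variation of $u$ on balls of a fixed radius tends to zero at infinity, so $\psi^*\A_v(K)\subseteq\A_u(K)$ for every $K$. Hence
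\begin{equation}\label{inv}
\Pi(v)\le\Pi(u),
\end{equation}
with no dependence on the constants of $\phi$.

Our first lemma supplies test functions. Call a triangle \emph{generic} if no core edge is within two steps, in the adjacency of edges, of any of its edges.

\begin{lemma}\label{L1}
Let $q=q(X)$ and let $t_0$ be generic. There is a 1-cochain $\omega$ with $\delta\omega=1_{t_0}$ and $\sum|\omega(e)|^q<\infty$, whose primitive $u$ with values in $\TT$ satisfies
\[
\Pi(u)\le(1+o(1))\,3^{1-q}D/\theta .
\]
\end{lemma}

Call $v$ \emph{balanced} if $\EE<\infty$ and no change at finitely many vertices lowers the energy by more than $\EE/(10n)$. Given a base, call an edge $f$ with $j(f)\le g+2r$ a \emph{jump} if it is a root, or if $a(f)>0.6\,a(e)$ for its parent $e$. Put
\[
J=\sum_{f\text{ a jump}}a(f)^q,\qquad S=\sum_{j(e)\le g}a(e)^q .
\]
In the next two lemmas $q\le q(X)$, the function $v$ is balanced, and the base is arbitrary.

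\begin{lemma}\label{L2}
$J\le(1+o(1))\,\theta S$.
\end{lemma}

\begin{lemma}\label{L3}
$\Pi(v)\ge(1-o(1))\,DS$.
\end{lemma}

\section{Proof of Lemma \ref{L1}}\label{P1}

Take $t_0$ as base, and put $\omega=1/3$ on its three cyclically oriented edges. Whenever $\omega(xy)\ne0$ and $xyz$ is outward for $e=xy$, put
\[
\omega(xz)=\alpha\,\omega(xy),\qquad\omega(zy)=(1-\alpha)\,\omega(xy),
\]
where $\alpha$ attains $m(c(xz),c(zy))$. There are two \emph{exceptional} cases, in which $\alpha\in\{0,1\}$ instead. If one child is a core edge, it gets 0. Otherwise, if $j(e)\ge g$, the nonhorizontal child gets 0. All remaining edges get 0.

By $(*)$ the support contains no core edge and has $j\le g+1$. So every triangle on a support edge is $t_0$ or is outward for a support edge, and $\delta\omega=1_{t_0}$. Thus $\omega$ has a primitive $u$ modulo 1.

\medskip\noindent\emph{Energy.}
Give $e$ the weight $c(e)|\omega(e)|^q$. Let $M_i$ be the weight of the $i$th generation below the edges of $t_0$, and $Y_i$ the weight of its members that have an exceptional triangle. By \eqref{eigen},
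\[
M_{i+1}\le(1-\theta)M_i+2DY_i .
\]
A step from parent to child multiplies weight by $(1+o(1))/(2D)$ if it is not exceptional, and by at most 2 in any case.

Let $k=g/2$, and consider the descendants $k$ generations below a support edge. Those with $j\ge g$ are reached by raising $j$ at every step. There are at most $((1+\eta)D)^k$ of them, and a line of nonzero weight leading to one has at most one exceptional step. At most one of the descendants has a core child, and its line also has at most one exceptional step. Hence, for $i\ge k$,
\[
Y_i\le(4D\cdot0.51^k+2D^{1-k})M_{i-k}\le e^{-g/4}M_{i-k}.
\]
For $i<k$, at most three edges in all contribute to the $Y_i$. They are in generation at least 2, since $t_0$ is generic, so $\sum_{i<k}Y_i=O(M_0/D^2)$. Summing the recursion gives
\begin{equation}\label{energy}
\sum_e|\omega(e)|^q\le(1+o(1))\,3^{1-q}/\theta .
\end{equation}

\noindent\emph{Persistence.}
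If $j(e)\le g+1$ and $z$ is the third vertex of an outward triangle of $e$, then $u(z)\in I_e$. Also $u(y)=u(x)$ whenever $j_x(y)\ge g+2$. So every vertex used in building a cycle $Z(t,t^*)$ at $e$ has its $u$-value in $I_e$.

Fix $(\xi,\lambda)$, and let a class $\mathfrak a$ have representatives $W_0,W_1$ supported where $u\in K_0$ and $u\in K_1$ respectively. Write $W_1-W_0=\delta\chi$ off a finite set. The representative $W_1-\delta(\chi1_{\{u\in K_1\}})$ is supported, off a finite set, on edges with exactly one end in $u^{-1}(K_1)$, and these lie in the support of $\omega$. Hence $\mathfrak a$ is a finite combination of $[t_0]$ and classes of outward triangles of support edges.

Call a support edge $e$ \emph{long} if $I_e$ meets both $K_0$ and $K_1$. We claim that only long edges are needed. Among the other edges whose outward triangles occur in the combination, take $e$ of highest level. For outward triangles $t,t^*$ of $e$, the cycle $Z(t,t^*)$ misses the support of $W_0$ or of $W_1$, so it pairs to zero with $\mathfrak a$. Its other triangles have higher level than $e$, and they contain no long edge since their values lie in $I_e$. So $t$ and $t^*$ have the same coefficient. Subtracting a multiple of $\delta1_e$ now replaces all the outward triangles of $e$ by its one remaining triangle. Finitely many such steps prove the claim.

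For a long edge, $I_e$ contains either $[\xi,\xi+\lambda]$ or the opposite gap between $K_0$ and $K_1$. That gap has length at least $1/4$, so the second case occurs only for edges of $t_0$. Therefore
\[
N_u(\xi,\lambda)\le4D+(1+\eta)D\cdot\#\{e:[\xi,\xi+\lambda]\subseteq I_e\}.
\]
Integrate and use \eqref{energy}, noting that $3^{1-q}/\theta\to\infty$.\qed

\section{Proof of Lemma \ref{L2}}\label{P2}

Let $\EE_h$ be the energy on horizontal edges. We first show that
\begin{equation}\label{hor}
\EE\le e^{o(g)}\EE_h .
\end{equation}
Fix $x$. Let $U$ be the set of its neighbors $y$ with $|y|>|x|$, and $U'$ the set of its other neighbors. Let $A_x$ and $A_x'$ be the sums of $a(xy)^q$ over $U$ and $U'$. We have $|U'|=O(gD)$, while $(*)$, applied to galleries around $x$, gives $|U|+|U'|\ge(D/2)^g$.

By Proposition~\ref{link}, a stationary walk of length $k=\lceil2\log n\rceil$ in $L_x[U]$ has any given pair of ends with probability at least $1/(3|U|^2)$. The triangle inequality along this walk shows that for some $\zeta\in\TT$,
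\[
B_x:=\sum_{y\in U}d(\zeta,v(y))^q\le k^q\sum_{yz\in L_x[U]}a(yz)^q .
\]
The edges on the right are horizontal, so $\sum_xB_x\le e^{o(g)}\EE_h$.

Put $b=d(\zeta,v(x))$. Then $|U|b^q\le2^q(A_x+B_x)$, and $(a+b)^q\le1.1a^q+(20qb)^q$ for all $a\ge0$. So resetting $v(x)$ to $\zeta$ lowers the energy by at least
\[
A_x-B_x-0.1A_x'-|U'|(20qb)^q\ \ge\ 0.9A_x-2B_x-0.1A_x' .
\]
Gains at vertices in one fiber of $\tX\to X$ add, and there are $n$ fibers. As $v$ is balanced, the right sides sum to at most $\EE/10$. Since $\sum A_x=\EE-\EE_h$ and $\sum A'_x=\EE+\EE_h$, we get \eqref{hor}.

\medskip
Now we compare each edge with its children, using weights that discount large $j$ and nearby cores. Put $\tau_j=(3/2)^{j-g-3r}$. Put $\nu(e)=1-D^{-(i+1)/2}$ if there is a core edge $i$ generations below $e$ with $0\le i\le g$, and $\nu(e)=1$ otherwise; by $(*)$ there is at most one such edge. For $j(e)\le2g$ let
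\[
\kappa(e)=c(e)\,\nu(e)\,(1+\tau_{j(e)})^{-\beta},\qquad w(e)=\kappa(e)\,a(e)^q .
\]
Note that $\kappa(e)=1+o(1)$ when $j(e)\le g+2r$.

Let $j=j(e)<2g$. For an outward triangle $s$ with children $e',e''$, put $m_s=m(\kappa(e'),\kappa(e''))$. Since $a(e)\le a(e')+a(e'')$,
\[
\Delta_s:=w(e')+w(e'')-m_s\,a(e)^q\ge0 .
\]
As $q\le q(X)$, \eqref{eigen} holds with ``$\ge$'', and each of its terms is $(1+o(1))/D$. We claim that, summing over outward triangles,
\[
\sum_s\nu(e')\nu(e'')\,m(c(e'),c(e''))\ge(1-\theta)(1-D^{-g/2})\,\nu(e)\,c(e).
\]
Indeed, if $e$ is a core edge, then at most 37 terms of \eqref{eigen} are missing, all children have $\nu=1$, and $\nu(e)=1-D^{-1/2}$. Otherwise no term is missing, and at most one child has $\nu<1$. That child costs at most $2D^{-1-i/2}$, where the core edge is $i\le g+1$ generations below $e$. This is covered by $\nu(e)$ if $i\le g$, and by $D^{-g/2}$ if $i=g+1$.

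One child has $j$-value $j+1$ and the other has $j$-value at most 2. By the formula for $m$, including the factors $(1+\tau)^{-\beta}$ multiplies $m(c(e'),c(e''))$ by at least $(1+0.51\tau_{j+1}+\tau_2)^{-\beta}$. Since $\beta\tau_2=o(\theta)$,
\begin{equation}\label{sub}
\sum_sm_s\ \ge\ \big(1-(1+o(1))\theta\big)\left(\frac{1+\tau_j}{1+0.8\tau_j}\right)^{\beta}\kappa(e).
\end{equation}
The middle factor is at least 1 always, and at least $1+e^{-o(g)}$ when $j>g$.

Let $M$ be the total $w$-weight of the forest, $R$ that of its roots, and $M',M''$ those of its edges with $g<j<2g$ and with $j=2g$. Every edge is a root or a child, so summing \eqref{sub} gives
\[
R+\sum_s\Delta_s+e^{-o(g)}M'\le(1+o(1))\theta M+M''.
\]
By \eqref{hor}, $M''\le2(3/2)^{-(g-3r)\beta}\EE=o(\theta M)$. It follows that $M'=o(M)$, so $M=(1+o(1))S$, and
\[
R+\sum_s\Delta_s\le(1+o(1))\theta S .
\]
Finally, suppose a child $f$ of $e$ in $s$ is a jump. Then $m_sa(e)^q\le3\cdot2^{-q}a(e)^q=o(a(f)^q)$. So $\Delta_s$ is at least $1-o(1)$ times the sum of $a^q$ over the jumps among its two children. The lemma follows.\qed

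\section{Proof of Lemma \ref{L3}}\label{P3}

Let $e=xy$ have $j(e)\le g$, and let $t$ be an outward triangle of $e$. Assume that the first $r$ generations below $e$ through $t$ contain no core edge. By $(*)$ this excludes at most one $t$.

A \emph{wall} for $t$ is a set of edges formed as follows: choose one of the two children in $t$, and then, for every chosen edge, choose one child in each of its outward triangles. We require that no chosen edge be a core edge or have $j>g+2r$. Every triangle other than $t$ then contains zero or two edges of the wall. So, with signs fixed recursively, the wall supports a cochain $W$ with $\delta W=1_t$.

We choose a random wall near either end of $e$, say $x$. For the first $r$ generations take the child containing $x$. After that, use the first of these rules that applies:
\begin{itemize}
\item if one child is a core edge, take the other;
\item if the parent has $j\ge3$, take the horizontal child;
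\item toss a fair coin.
\end{itemize}
By $(*)$ the first rule applies at most once in any three consecutive steps of a line. So $j$ stays at most $g+r+1$, and any three consecutive steps after generation $r$ include a toss. A given edge in generation $i$ is therefore chosen with probability at most $2^{(r+3-i)/3}$.

Let $J_i(e)$ be the sum of $a^q$ over the jumps $i$ generations below $e$, and put
\[
\Xi(e)=\sum_{i\ge1}\big(2^{(r+3-i)/3}J_i(e)\big)^{1/q}.
\]
Let $b_i$ be the largest value of $a$ on a jump in generation $i$ of the wall, or 0 if there is none. Then $\mathbb E\,b_i^q\le2^{(r+3-i)/3}J_i(e)$, so some wall has $\sum b_i\le\Xi(e)$.

For this wall, the largest value $a_i$ of $a$ in generation $i$ satisfies $a_i\le0.6a_{i-1}+b_i$, where $a_0=a(e)$. Edges of generation $r$ contain $x$, and each later edge meets its parent. So on generations $r$ and beyond, $v$ stays within
\begin{equation}\label{osc}
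\sum_{i\ge r}a_i\le2.5\big(0.6^ra(e)+\Xi(e)\big)
\end{equation}
of $v(x)$. Deleting the finitely many earlier edges does not change the class represented by $W$.

Call $e$ \emph{good} if $a(e)>0$ and $\Xi(e)\le a(e)/(10q^2)$. Then \eqref{osc} is at most $a(e)/q^2$. So $[t]$ has a representative on whose support $v$ is within $a(e)/q^2$ of $v(x)$, and another on whose support $v$ is equally close to $v(y)$.

Good edges carry almost all of $S$. Indeed $\sum_eJ_i(e)\le J$ for each $i$, so Minkowski's inequality gives $\sum_e\Xi(e)^q\le2^{(r+3)/3}(5q)^qJ$. By Lemma~\ref{L2}, the edges that are not good contribute to $S$ at most
\begin{equation}\label{loss}
(10q^2)^q\sum_e\Xi(e)^q\le e^{o(g)}\theta S=o(S).
\end{equation}

Say that a good edge $e$ \emph{serves} $(\xi,\lambda)$ if $\lambda\ge0.9a(e)$ and $[\xi,\xi+\lambda]$ lies in $I_e$, at distance more than $a(e)/q^2$ from its ends. The pairs served by $e$ have $\mu$-measure $(1-o(1))a(e)^q$. Omit one outward triangle $t^*$ of each good edge, namely the excluded one if there is one. If $e$ serves $(\xi,\lambda)$, the classes of its other outward triangles lie in $\A_v(K_0)\cap\A_v(K_1)$.

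These classes, taken over all good edges, are linearly independent. For given a nontrivial relation, take a triangle $t$ of highest level occurring in it and pair with $Z(t,t^*)$; only $t$ contributes. So $N_v(\xi,\lambda)$ is at least $(1-o(1))D$ times the number of edges serving $(\xi,\lambda)$. Integrating and using \eqref{loss} proves the lemma.\qed

\section{Proof of Theorem \ref{det}}\label{PT}

Let $\phi:\tX\to\tX'$ be a quasi-isometry with quasi-inverse $\psi$; for (a), $X'=X$. Exchanging the two complexes if necessary, assume $q:=q(X')\le q(X)$.

\medskip\noindent\emph{Triangles.}
We claim that for every generic triangle $t'$ of $\tX'$ there is a triangle $\Theta t'$ of $\tX$ with
\begin{equation}\label{tri}
\phi^*[t']=\pm[\Theta t'].
\end{equation}
Take $\omega$ and $u$ from Lemma~\ref{L1}, applied to $t'$. Let $v$ agree with $u\circ\phi$ off a finite set, and lift its increments to a cochain $W$ with values in $[-1/2,1/2]$. Then $W=\phi^*\omega$ off a finite set, so $W$ represents $\phi^*[t']\ne0$. The values of $\delta W$ lie in $\{0,\pm1\}$. Call the triangles where it is nonzero \emph{vortices}.

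There is at least one vortex, and the values of $a$ on its edges sum to at least 1. So the energies of all such $v$ are bounded away from zero, and we can choose $v$ balanced by taking its energy close enough to the infimum. By the three lemmas and \eqref{inv}, for \emph{every} base we have
\begin{equation}\label{key}
J\le(1+o(1))\,\theta\,\Pi(v)/D\le(1+o(1))\,3^{1-q}.
\end{equation}

Any edge is a root for some base, so $a(e)\le(1+2/q)/3$ for all $e$. Hence every edge $f$ of a vortex has $a(f)\ge(1-4/q)/3$, and so $a(f)^q\ge3^{-q}/100$. Now take a vortex as base. By convexity its edges contribute at least $3^{1-q}$ to $J$. A second vortex would have an edge $f$ outside the base with $j(f)\le2$: take a horizontal edge, or, if that lies in the base, one of the other two. This $f$ would be a jump, since $a(f)>0.6\max a$, contradicting \eqref{key}. So there is exactly one vortex, and \eqref{tri} holds.

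By Proposition~\ref{cycles}(a), $\Theta$ is well defined and injective. Also $\Theta t'$ is at bounded distance from $\psi(t')$. To see this, note that $\delta\phi^*\omega$ has bounded integer entries and is supported at bounded distance from $\psi(t')$. Up to deck transformations there are finitely many such cochains, and the class of each is $\pm[t]$ for at most one $t$. The bound depends only on the complexes and the quasi-isometry constants.

\medskip\noindent\emph{Edges.}
Suppose all triangles on an edge $e'$ of $\tX'$ are generic. Suitably oriented, their classes sum to zero. So their images under $\Theta$ form the support $F$ of a cochain $\delta h$ with values in $\{0,\pm1\}$, where $h$ is finitely supported. By Proposition~\ref{cycles}(a), some edge $e$ lies in more than $0.9D$ triangles of $F$. For one choice of sign, $\delta h\pm\delta1_e$ vanishes on at least $0.45D$ of these, so its support has size less than $0.9D$. It is then zero, by Proposition~\ref{cycles}(a) again. Thus $F$ is exactly the set of triangles on $e$, and we put $\Theta e'=e$. This map is injective and preserves degrees.

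Call an edge of $\tX'$ \emph{remote} if it is at least five adjacency steps from every core edge. Then $\Theta$ is defined on a remote edge and on all edges adjacent to it, so it preserves the profile of a remote edge.

Every vertex lies in a remote edge, and the remote edges are connected under adjacency. Indeed, by $(*)$ an edge at distance $i\le4$ from the cores lies in a triangle whose other two edges are at distance $i+1$. So the ends of any edge are joined by a path of remote edges. Also by $(*)$, a remote edge is adjacent to at most one edge that is not remote. So by Proposition~\ref{link} the remote edges at each vertex are connected in its link. In particular remote edges exist, which proves (b).

Under the hypothesis of (a), a remote edge $e'$ and its image lie over the same edge of $X$. So $\Theta e'=\gamma_{e'}e'$ for a unique deck transformation $\gamma_{e'}$. If remote edges $e',f'$ lie in a triangle $t'$, then $\Theta t'$ lies over the same triangle of $X$ as $t'$, and so $\gamma_{e'}=\gamma_{f'}$. By connectivity all the $\gamma_{e'}$ equal a single $\gamma$. Hence $\psi$ is at bounded distance from $\gamma$, and $\phi$ from $\gamma^{-1}$.

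For uniqueness, a deck transformation at bounded distance from the identity acts trivially on $\A$. It therefore fixes every generic triangle, and so is trivial.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $f:\Lambda\to\Gamma$ be a quasi-isometry with quasi-inverse $\bar f$. The maps $f\lambda\bar f$, $\lambda\in\Lambda$, are quasi-isometries of $\Gamma$ with common constants, so each is within a common distance of a translation $\gamma_\lambda$. By uniqueness, $\lambda\mapsto\gamma_\lambda$ is a homomorphism. It is at bounded distance from $f$, so its kernel is finite and its image has finite index.
\end{proof}

\section{Coda}\label{Coda}

Theorem~\ref{main} covers only the beginning of the hyperbolic phase, and it starts a polylogarithmic factor above the threshold of \cite{DHK}. We expect its conclusions to hold whenever $np^2\ge(3/2+\eps)\log n$ and $p\le n^{-1/3-\eps}$, but have not proved this.

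The lower bound in \eqref{range} mainly serves to keep the degrees and the weights of Proposition~\ref{weights} nearly constant, and it looks like a technical matter. The upper bound is more serious. The estimate \eqref{loss} needs $\theta\le q^{-Cq}$ for a constant $C$, while the forest describes $\tX$ only up to errors exponentially small in $g=O(\log n/\log D)$. To reach $D=n^{c}$ one would presumably need to work at the exact critical exponent, with a regularity theorem for energy minimizers in place of Lemma~\ref{L2}.

\begin{thebibliography}{99}\small
\bibitem{Babson} E. Babson, Fundamental groups of random clique complexes, arXiv:1207.5028.
\bibitem{BK} M. Bourdon and B. Kleiner, Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, \emph{Groups Geom. Dyn.} 9 (2015).
\bibitem{BP} M. Bourdon and H. Pajot, Rigidity of quasi-isometries for some hyperbolic buildings, \emph{Comment. Math. Helv.} 75 (2000).
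\bibitem{BP2} M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, \emph{J. Reine Angew. Math.} 558 (2003).
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{CEHM} D. Cohen-Steiner, H. Edelsbrunner, J. Harer and Y. Mileyko, Lipschitz functions have $L_p$-stable persistence, \emph{Found. Comput. Math.} 10 (2010).
\bibitem{CFH} A. Costa, M. Farber and D. Horak, Fundamental groups of random clique complexes, arXiv:1312.1208.
\bibitem{DHK} B. DeMarco, A. Hamm and J. Kahn, On the triangle space of a random graph, \emph{J. Comb.} 4 (2013).
\bibitem{DK} C. Dru\c tu and M. Kapovich, \emph{Geometric Group Theory}, Amer. Math. Soc., 2018.
\bibitem{DM} C. Dru\c tu and J. M. Mackay, Random groups, random graphs and eigenvalues of $p$-Laplacians, arXiv:1607.04130.
\bibitem{Frost} J. Frost, Round trees and conformal dimension in random groups: low density to high density, arXiv:2204.05165.
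\bibitem{Gromov} M. Gromov, \emph{Asymptotic Invariants of Infinite Groups}, Cambridge Univ. Press, 1993.
\bibitem{HKP} C. Hoffman, M. Kahle and E. Paquette, Spectral gaps of random graphs and applications, arXiv:1201.0425.
\bibitem{JS} T. Januszkiewicz and J. \'Swi\k atkowski, Simplicial nonpositive curvature, \emph{Publ. Math. IH\'ES} 104 (2006).
\bibitem{Kahle} M. Kahle, Sharp vanishing thresholds for cohomology of random flag complexes, \emph{Ann. of Math.} 179 (2014).
\bibitem{IK} I. Kapovich, Small cancellation stability and isomorphism rigidity for generic finitely presented groups, arXiv:2608.17238.
\bibitem{KK} M. Kapovich and B. Kleiner, Hyperbolic groups with low-dimensional boundary, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 33 (2000).
\bibitem{LM} N. Linial and R. Meshulam, Homological connectivity of random 2-complexes, \emph{Combinatorica} 26 (2006).
\bibitem{Mackay1} J. M. Mackay, Conformal dimension and random groups, arXiv:1011.3167.
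\bibitem{Mackay2} J. M. Mackay, Conformal dimension via subcomplexes for small cancellation and random groups, arXiv:1409.0802.
\bibitem{Mehta} M. Mehta, Integer homology of random flag complexes and bouquets of 3-spheres, arXiv:2612.49161.
\bibitem{Ollivier} Y. Ollivier, \emph{A January 2005 Invitation to Random Groups}, Ensaios Mat. 10, 2005.
\bibitem{Opp} I. Oppenheim, Local spectral expansion approach to high dimensional expanders, Part I: Descent of spectral gaps, \emph{Discrete Comput. Geom.} 59 (2018).
\bibitem{Pansu} P. Pansu, M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.} 129 (1989).
\bibitem{Xie} X. Xie, Quasi-isometric rigidity of Fuchsian buildings, \emph{Topology} 45 (2006).
\bibitem{Zuk} A. \.Zuk, Property (T) and Kazhdan constants for discrete groups, \emph{Geom. Funct. Anal.} 13 (2003).
\end{thebibliography}

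\end{document}
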